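# Asynchronous Byzantine agreement with optimal resilience in near-quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In asynchronous Byzantine agreement, $n$ players must settle on a common bit although up to $f$ of them are corrupted and messages may be delayed arbitrarily. We consider the full-information model, in which a computationally unbounded adversary sees every state and corrupts players adaptively. Agreement requires $n\ge 3f+1$, and the best published latency at this threshold is $\tilde O(n^{12})$. We give a protocol for every $n\ge3f+1$ that terminates with probability one after $O(n^2\log^4 n)$ expected rounds of reliable broadcast, with polynomial communication and computation. This also beats the $\tilde O(n^{5/2})$ bound known for $f<n/400$ with exponential computation. If only $t$ players are actually corrupted, the bound drops to $O((t+1)n\log^4 n)$. The protocol runs a random walk and audits its increments with martingale tests.

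## 1 Introduction

Byzantine agreement asks $n$ players, each holding a bit, to output a common bit even if $f$ of them deviate from the protocol. In an asynchronous network no deterministic protocol can do this [12], and a randomized one needs $n\ge 3f+1$ [8]. With private channels, the players can share secrets and toss a common coin quickly [9].

In the *full-information model* there are no secrets. The adversary sees each coin as soon as it is tossed, chooses the order in which messages arrive, and decides whom to corrupt as the execution unfolds. The classical protocols [6, 7] take exponential time in this model. King and Saia [19] obtained the first polynomial bound, for a small constant fraction of corruptions. Huang, Pettie and Zhu [15, 16] reached the optimal resilience, but their latency grows to $\tilde O(n^{12})$ at $n=3f+1$ (Table 1).

The threshold is hard because the adversary can delay $f$ honest players. The remaining $f+1$ then face $f$ corrupted ones, so a protocol that excludes suspects cannot afford to exclude even one honest player too many. This raises the question of whether optimal resilience must be paid for with a large polynomial factor in speed.

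| Protocol | Resilience | Latency | Local computation |
|---|---|---|---|
| Bracha [7] | $f<n/3$ | $2^{\Theta(n)}$ | polynomial |
| King and Saia [19] | $f<n/400$ | $\tilde O(n^{5/2})$ | exponential |
| King and Saia [19] | $f<n/(0.87\cdot10^9)$ | $O(n^3)$ | polynomial |
| Huang et al. [16] | $n=(3+\varepsilon)f$ | $\tilde O(n^4/\varepsilon^8)$ | polynomial |
| Huang et al. [16] | $n=3f+1$ | $\tilde O(n^{12})$ | polynomial |
| **This paper** | $n\ge3f+1$ | $O(n^2\log^4 n)$ | polynomial |

*Table 1: Agreement against an adaptive full-information adversary. The earlier bounds are as stated in [16].*

### 1.1 Our contribution

**Our theoretical contribution.** We show that $O(n^2\log^4n)$ rounds suffice at optimal resilience (Theorem 3.1). This improves every bound in Table 1, whatever its resilience or computational cost. The protocol also adapts to the unknown number of actual corruptions. We do not prove that the worst-case bound is optimal; the published lower bound on latency is $\Omega(n)$ [2, 4] (see [16]).

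**Our methodological contribution.** Correlation tests and fractional blacklisting come from [15, 16], and deciding by a random walk comes from the crash-fault literature [1, 3]. Our protocol, `AuditWalk`, combines them using three new steps.

1. It does not toss a sequence of common coins. It runs a walk in which *either* exit yields agreement, so the adversary's only option is to keep the walk bounded.
2. Expanding the square of the walk shows that this must leave a trace, either in one player's votes or in the concurrent votes of two players. A pair can therefore be tested on single votes. In [16], each observation of a pair takes more than $n$ rounds.
3. Disputes are settled by greedy subtraction followed by averaging. This preserves the balance between honest and corrupted exclusions exactly, although the players never agree on who is excluded.

### 1.2 Paper outline

Section 2 fixes the model and recalls how reliable broadcast turns an execution into a graph. Section 3 presents `AuditWalk` and proves that its decisions are always correct. Section 4 bounds the number of rounds. Related work and the proof of one concentration lemma are in the Supplementary Material.

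## 2 Asynchronous agreement with full information

### 2.1 The setting

There are $n\ge3f+1$ players, with $f\ge1$, joined by authenticated channels. Each has an input in $\{-1,1\}$ and can toss fair coins. The adversary knows the entire past, but not future coins. It schedules all messages and may at any time corrupt a player, up to $f$ in total. It then controls that player, including its undelivered messages.

Let $B$ be the set of players that are ever corrupted and $H$ its complement. The players in $H$ are *honest*, and messages between them eventually arrive. A player is *uncorrupted* at a given time if it has not been corrupted yet.

*Agreement* means that all honest outputs coincide. *Validity* means that the output is the input of an honest player. The *latency* is the time until all honest players have produced an output, when all start at time $0$ and message delays are at most $1$.

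### 2.2 The broadcast graph

We use one published protocol as a subroutine.

**Fact 1** (Reliable broadcast [7]). *There is a deterministic protocol by which a sender broadcasts a message, in which each player sends $O(n)$ messages, such that:*

1. *Uncorrupted players never deliver different messages. If the sender is honest, they deliver only its message, and only after it was sent.*
2. *Once an honest sender has sent its message and all honest players have joined, they all deliver it within $3$ message delays.*
3. *Once an uncorrupted player has delivered and all honest players have joined, they all deliver within $2$ message delays.*

As in [18], each player broadcasts one *vertex* per round. Its round-$0$ vertex is its input. For $r\ge1$, its round-$r$ vertex consists of a sign and a set of exactly $n-f$ players that includes itself. The round-$(r-1)$ vertices of these players are the *parents*. Ancestors are parents, parents of parents, and so on.

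A player *accepts* a well-formed vertex once it has delivered it and accepted its parents. It creates its round-$r$ vertex as soon as it has accepted $n-f$ vertices of round $r-1$, including its own. At that moment it joins all round-$r$ broadcasts, having buffered their messages until then.

Let $\mathcal G$ be the set of vertices that are created by an honest player or accepted by an uncorrupted one. By Fact 1, $\mathcal G$ has at most one vertex per player and round, and it is closed under taking parents. Unless stated otherwise, "vertex" means an element of $\mathcal G$. Every quantity we attach to a vertex, other than its sign, is a function of its owner and its ancestors. A corrupted player can thus only choose its input, parents and signs, or fall silent.

**Lemma 2.1.** *If no honest player stops before round $r$, then every honest player creates its round-$r$ vertex. It does so by time $3r$ if delays are at most $1$.*

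*Proof.* We use induction. Suppose all honest players have created their round-$(r-1)$ vertices, and hence joined all broadcasts up to that round. Each ancestor of these vertices has been delivered by an honest player. By Fact 1, within three further delays all honest players deliver these ancestors and the vertices themselves. They then create their round-$r$ vertices. ∎

The next lemma collects standard facts. Part (a) is approximate agreement by averaging [10], and part (c) is the common core property [9, 18].

**Lemma 2.2.**

*(a) Suppose the vertices of a round carry numbers that differ by at most $d$. Then the averages over the parents of any two vertices of the next round differ by at most $d/2$.*

*(b) A common ancestor of all parents of some round-$r$ vertex is an ancestor of every vertex in rounds $\ge r$.*

*(c) If round $r+3$ has a vertex, then some $n-f$ vertices of round $r$ are ancestors of every vertex in rounds $\ge r+3$.*

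*Proof.* Two parent sets in the same round share all but at most $f$ of their $n-f$ elements. This gives (b), and it gives (a) because $f/(n-f)\le1/2$.

For (c), fix a vertex of round $r+3$. Its $n-f$ parents have $(n-f)^2>nf$ links into round $r+1$. Hence some vertex $w$ of round $r+1$ is a parent of at least $f+1$ vertices of round $r+2$. Every vertex of round $r+3$ has one of these as a parent. The parents of $w$ are therefore as required. ∎

## 3 Agreement by an audited random walk

### 3.1 The `AuditWalk` algorithm

**Schedule.** Let $\nu=n+1$. From round $2$ on, rounds are grouped into phases $\varphi=1,2,\dots$ with parameters

$$T=2^\varphi n,\quad \Lambda=4\lceil\log_2(nT)\rceil,\quad \theta=\Lambda\sqrt{8T},\quad \eta=(nT)^{-2},\quad \ell=\lceil\log_2(10\nu/\eta)\rceil .$$

A phase consists of $\lfloor\log_2n\rfloor+1$ *epochs*. An epoch consists of *steps* $1,\dots,T+1$, and a step consists of $\ell$ rounds. The vertices in the last round of a step are called *heads*. Since $n\ge4$,

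$$T\ge8,\qquad \ell\ge4,\qquad \nu\le\tfrac54n,\qquad 20\le\Lambda\le\theta/8,\qquad \sqrt{2T\Lambda}+1\le\theta/8. \tag{1}$$

**State.** Each vertex from round $1$ on *passes on* a number and a vector in $[0,1]^n$, whose $p$-th entry is the *credit* of player $p$. A round-$1$ vertex passes on $5\nu\sigma$ and $(1,\dots,1)$, where $\sigma$ is the majority input of its parents, with ties going to $+1$.

For a later vertex $v$, let $D(v)$ and $\rho(v)$ be the averages of what its parents pass on. A vertex that is not a head passes these on unchanged. Heads follow Algorithm 1.

**Votes.** Algorithm 1 designates some heads as *votes*. The sign of a vote $v$ is written $x_v$, and all other signs are ignored. The following definitions refer only to votes of the current epoch. The *position* seen by a head $v$ is

$$Z(v)=D(v)+\sum_{\text{votes }u\text{ that are ancestors of }v}x_u .$$

A *block* is a run of consecutive votes of one player. Two votes are *concurrent*, written $u\parallel v$, if neither is an ancestor of the other. For $p\neq q$, define

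$$L_p(i)=\sum_{v}x_vZ(v),\qquad C_{pq}(i,j)=\sum_{u\parallel v}x_ux_v,$$

where $v$ ranges over the first $i$ votes of $p$, and $u$ over the first $j$ votes of $q$. Without arguments, $L_p$ and $C_{pq}$ denote these sums over all votes of the epoch in $\mathcal G$.

The statistic $L_p$ is very negative if $p$ steers the walk back towards zero. The statistic $C_{pq}$ is very negative if one of the two players cancels votes of the other that it claims not to have seen.

> **Algorithm 1** (`AuditWalk`: a head $v$ of player $p$ in step $s$).
>
> 1. **Decide.** If $|Z(v)|\ge5\nu$, then $v$ decides $\operatorname{sign}Z(v)$.
> 2. **Push.** Let $g(z)=3\nu\operatorname{sign}(z)\mathbf 1\{|z|>2\nu\}$. Pass on $D(v)+g(Z(v))$ if $s\le T$, and $Z(v)+g(Z(v))$ if $s=T+1$.
> 3. **Retire.** Player $p$ is *retired* at $v$ if it was retired at an earlier head of this phase, or if one of the following holds:
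>    - (R1) $\rho_p(v)\le1/(2n)$;
>    - (R2) some block of $m$ earlier votes of $p$ has a sum exceeding $\sqrt{2m\Lambda}$ in absolute value;
>    - (R3) $|L_p(i)|>5\nu\sqrt{2T\Lambda}$, where $i$ is the number of earlier votes of $p$.
> 4. **Vote.** The head $v$ is a vote if $s\le T$, $v$ does not decide, $p$ is not retired at $v$, and every earlier vote of $p$ is an ancestor of every parent of $v$. An uncorrupted player then draws $x_v$ by a fair toss, after fixing the parents.
> 5. **Settle disputes.** A pair $\{q,q'\}$ is *disputed at $v$* if $|C_{qq'}(i,j)|>\theta$ for some $i,j$ such that the first $i$ votes of $q$ and the first $j$ votes of $q'$ are ancestors of $v$. Start from $\rho(v)$ and go through the disputed pairs in lexicographic order. For each, subtract the smaller of the two current credits from both. Pass on the result. In the last step of a phase, pass on $(1,\dots,1)$ instead.

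A player outputs the first decision made by one of its own heads. It continues through its head in the following step and then stops creating vertices, while still serving the broadcasts it has joined.

**Theorem 3.1.** *Let $n\ge3f+1$. `AuditWalk` satisfies agreement and validity in every execution. Suppose the adversary corrupts at most $t\le f$ players, where $t$ is unknown to the protocol. Then all honest players produce an output with probability one. The number of rounds and the latency are*

$$O\big((t+1)\,n\log^4n\big),$$

*both in expectation and with probability at least $1-n^{-3}$. In round $r$ the honest players send $O(n^3)$ messages of $O(n+\log r)$ bits, and their computation is polynomial in $n$ and $r$.*

The idea is to count the votes of an undecided epoch in two ways. The common core forces many votes. On the other hand, each vote adds one to the square of the walk, and this must be offset through the statistics $L_p$ and $C_{pq}$. The audits limit how much each corrupted player can offset. The two counts are compatible only if many corrupted players retire, and that cannot happen in every epoch of a phase.

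### 3.2 Decisions are always consistent

Fix an epoch. Let $X_s$ be the sum of all votes of step $s$. If step $s$ has a head, pick one, let $D_s$ be its value of $D$, and set

$$Z_s=D_s+X_1+\dots+X_{s-1}.$$

This is a reference position for the analysis. No player needs to know it.

**Lemma 3.2.**

*(a) Among a player's votes in steps $\le s$, all but possibly the last are ancestors of every head in steps $\ge s$.*

*(b) At two heads of the same step, $D$ and each coordinate of $\rho$ differ by at most $\eta$.*

*(c) Every head $v$ of step $s$ satisfies $|Z(v)-Z_s|\le n+\eta\le\nu$.*

*Proof.* For (a), apply line 4 and Lemma 2.2(b) to the last of these votes. By (a), a head misses at most one earlier vote per player, so (b) for a given step implies (c) for that step.

We prove (b) by induction over all steps. The numbers passed on in round $1$ differ by at most $10\nu$. If (b) and (c) hold for a step, the numbers passed on by its heads differ by at most $2\nu+6\nu$. Credits differ by at most $1$. By Lemma 2.2(a), the $\ell$ averaging rounds of the next step reduce these differences to at most $10\nu2^{-\ell}\le\eta$. ∎

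We will also use that the pair $(D(v),\rho(v))$ at a head is a convex combination of the pairs passed on by the heads of the previous step.

**Proposition 3.3.** *If a head decides $\sigma$, then no head of the same step decides $-\sigma$, and every head of the next step decides $\sigma$. Consequently, agreement and validity hold, and all honest players produce an output at most one step after the first deciding head.*

*Proof.* Let $\sigma=+1$ and let the head belong to step $s$. By Lemma 3.2(c), $Z_s\ge4\nu$. Hence every head $v$ of step $s$ has $Z(v)\ge3\nu$ and $g(Z(v))=3\nu$.

If $s\le T$, then $Z_{s+1}\ge Z_s+3\nu-\eta-n\ge6\nu$, so every head of step $s+1$ has $Z\ge5\nu$. If $s=T+1$, every head passes on at least $6\nu$, so every head in the first step of the next epoch has $Z=D\ge6\nu$. The case $\sigma=-1$ is symmetric.

By induction, all decisions coincide. No honest player stops before its head in the step after the first decision, and Lemma 2.1 shows that it creates this head.

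Finally, suppose all honest inputs equal $\sigma$. Since $n-2f>f$, every round-$1$ vertex passes on $5\nu\sigma$, and all heads of the first step decide $\sigma$. If the honest inputs differ, both outputs are valid. ∎

## 4 An undecided walk must retire corrupted players

Fix an epoch. Let $V$ be its number of votes. Let $b$ be the number of players in $B$ that were not retired at any head in an earlier epoch of the phase. The contribution of the honest players is

$$M=\sum_{p\in H}L_p+\sum_{\{p,q\}\subseteq H}C_{pq}.$$

### 4.1 Few honest players retire

Call the epoch *regular* if the following hold.

- **(G1)** For every $p\in H$, each block of $m$ votes has a sum of absolute value at most $\sqrt{2m\Lambda}$, and $|L_p(i)|\le5\nu\sqrt{2T\Lambda}$ for all $i$.
- **(G2)** For all distinct $p,q\in H$ and all $i,j$, we have $|C_{pq}(i,j)|\le\theta$.
- **(G3)** $M^2\le16(b+1)n^2\Lambda^2V$.

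**Lemma 4.1.** *Against any adversary, an epoch is regular with probability at least $1-2(nT)^{-2}$.*

Each of these statistics becomes a martingale when the coins are listed in the order in which they are tossed. The details, which must account for $H$ being chosen adaptively, are in Supplementary Material S.2.

Let $\mu_p(s)$ be the largest value of $\rho_p$ among the heads of step $s$. Settling disputes only lowers credits, and averaging does not raise a maximum. Hence $\mu_p$ is nonincreasing over the steps of a phase.

**Lemma 4.2.** *If all epochs of a phase are regular, then at most $|B|$ honest players retire in that phase.*

*Proof.* By (G2), every disputed pair contains a player from $B$. The inequality

$$\sum_{p\in H}(1-\rho_p)\le\sum_{p\in B}(1-\rho_p) \tag{2}$$

holds at the start of the phase. It is preserved by each subtraction in line 5 and by averaging, so it holds at every head of the phase.

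By (G1), an honest player $p$ can retire only through (R1). From that step on, $\mu_p\le1/(2n)+\eta\le1/n$ by Lemma 3.2(b). Suppose $m$ honest players retire, and apply (2) at the head, latest in step order, where one of them first retires. This gives $m(1-1/n)\le|B|$. Since $|B|+1<n$, we conclude that $m\le|B|$. ∎

### 4.2 The audits bound every statistic

The next lemma is deterministic and covers corrupted players as well.

**Lemma 4.3.** *In every epoch, $|L_p|\le n\theta$ and $|C_{pq}|\le2\theta$ for all distinct players $p,q$.*

*Proof.* A player passes (R2) and (R3) at its last vote, and every vote has $|Z(v)|<5\nu$. By (1), every block therefore has a sum of absolute value at most $\sqrt{2T\Lambda}+1\le\theta/8$, and $|L_p|\le5\nu\theta/8\le n\theta$.

Now fix $p\neq q$. The votes of one player that are ancestors of a given vote form an initial segment, and those that are its descendants form a final segment. So the votes concurrent with it form a block. Hence changing $i$ or $j$ by one changes $C_{pq}(i,j)$ by at most $\theta/8$.

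Let $F(s)$ be the part of $C_{pq}$ in which both votes lie in steps $\le s$. Then $F(T)=C_{pq}$, and Lemma 3.2(a) gives $|F(s)-F(s-1)|\le2$. Let $i_s$ and $j_s$ count the votes of $p$ and $q$ in steps $\le s$, leaving out each player's last such vote. Then

$$|F(s)-C_{pq}(i_s,j_s)|\le\theta/4 .$$

If $|C_{pq}(i_s,j_s)|\le\theta$ for all $s\le T$, we are done. Otherwise, let $s$ be the first step where this fails. Then $s\ge2$ and $|F(s-1)|\le5\theta/4$. Put $k=\lceil\log_2n\rceil+2$, so that $2k\le\Lambda\le\theta/8$. It follows that

$$|F(s')|\le11\theta/8\qquad\text{for } s'=\min(s+k-1,T). \tag{3}$$

If $s'=T$, we are again done, so assume $s+k\le T$.

By Lemma 3.2(a), the pair $\{p,q\}$ is disputed at every head of every step $h\in\{s,\dots,s+k-1\}$. Each such head passes on credit $0$ for $p$ or for $q$. Thus, at any head $w$ of step $h+1$, there is a $\lambda\in[0,1]$ with

$$\rho_p(w)\le\lambda\mu_p(h),\qquad \rho_q(w)\le(1-\lambda)\mu_q(h).$$

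By Lemma 3.2(b),

$$\mu_p(h+1)\mu_q(h+1)\le(\rho_p(w)+\eta)(\rho_q(w)+\eta)\le\tfrac14\mu_p(h)\mu_q(h)+3\eta .$$

If step $s+k$ has no head, there are no further votes and (3) suffices. Otherwise, iterating gives

$$\mu_p(s+k)\mu_q(s+k)\le4^{-k}+4\eta\le1/(4n^2).$$

One factor, say $\mu_p(s+k)$, is therefore at most $1/(2n)$. By (R1), $p$ casts no vote in steps $\ge s+k$.

By Lemma 3.2(a), a vote of $q$ in these steps can be concurrent only with the last vote of $p$. The votes for which this happens form a block, so they change $F$ by at most $\theta/8$. Together with (3), this gives $|C_{pq}|\le2\theta$. ∎

### 4.3 Counting the votes in two ways

Throughout this subsection, we consider a phase in which all epochs are regular, and we assume that no head of this or any earlier phase decides. By Lemma 2.1, every round of the phase then has vertices.

**Proposition 4.4** (Few votes). *In each epoch of the phase,*

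$$V\le65\,(b+1)\big(n^2\Lambda^2+n\Lambda\sqrt T\big).$$

*Proof.* Since no head decides, Lemma 3.2(c) gives $|Z_s|\le6\nu$ for all $s$. For $s\le T$, we have

$$Z_{s+1}=Z_s+X_s+\gamma_s+e_s,$$

where $|e_s|\le\eta$ and $\gamma_s$ is a convex combination of the values $g(Z(v))$ at the heads of step $s$.

If one of these values is positive, then $Z_s>\nu$. In that case none of them is negative, and $Z_s+X_s>0$. The same holds with signs reversed. Hence $\gamma_s(Z_s+X_s)\ge0$, which gives

$$(Z_s+X_s)^2\le(|Z_{s+1}|+\eta)^2\le Z_{s+1}^2+13\nu\eta. \tag{4}$$

For a vote $v$ of step $s$, the definitions of $Z_s$ and $Z(v)$ give

$$Z_s=Z(v)+\big(D_s-D(v)\big)+\sum_{u\parallel v,\ u\text{ in a step}<s}x_u. \tag{5}$$

Any two votes of the same step are concurrent. So $X_s^2$ equals the number of votes in step $s$ plus twice the sum of $x_ux_v$ over the concurrent pairs within that step.

Expand the left side of (4), use (5) in the term $2Z_sX_s$, and sum over $s\le T$. Every concurrent pair of the epoch appears exactly once, with coefficient $2$. We obtain

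$$V+2\sum_pL_p+2\sum_{\{p,q\}}C_{pq}\le Z_{T+1}^2+T\eta(13\nu+2n)\le60n^2. \tag{6}$$

At most $b$ players of $B$ vote in the epoch. By Lemma 4.3, the terms $L_p$ and $C_{pq}$ that involve them sum to at most $3bn\theta$ in absolute value. The remaining terms sum to $M$. Hence $V\le60n^2+2|M|+6bn\theta$.

By (G3) and the inequality of arithmetic and geometric means, $2|M|\le V/2+32(b+1)n^2\Lambda^2$. Therefore

$$V\le120n^2+64(b+1)n^2\Lambda^2+12bn\theta .$$

The claim follows from $\Lambda\ge20$ and $\theta=\Lambda\sqrt{8T}$. ∎

Let $b'$ be the number of players in $B$ that are not retired at any head of the phase up to the end of the epoch. Define

$$a=n-f-2|B|+b,\qquad a'=n-f-2|B|+b'.$$

Since $n\ge3f+1$, we have $a\ge b+1$ and $a'\ge1$.

**Proposition 4.5** (Many votes). *In each epoch of the phase, $V\ge Ta'/4$.*

*Proof.* Let $s\le T-1$. By Lemma 2.2(c) and $\ell\ge4$, some $n-f$ heads of step $s$ are ancestors of every parent of every head of step $s+1$.

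By the end of the epoch, at most $|B|$ honest players have retired (Lemma 4.2), and so have $|B|-b'$ corrupted ones. Hence at least $a'$ of these $n-f$ heads belong to players that do not retire by then.

If such a player has a head in step $s+1$, that head meets all conditions of line 4 and is a vote. For each player there is at most one $s$ such that it has a head in step $s$ but none in step $s+1$. Thus $V\ge(T-1)a'-n$. This is at least $Ta'/4$, because $T\ge2n\ge8$ and $a'\ge1$. ∎

### 4.4 Proof of Theorem 3.1

Agreement and validity were shown in Proposition 3.3. Call a phase *long* if

$$T\ge10^8(t+1)n\Lambda^2 .$$

We claim that if a long phase has only regular epochs, then some head of this or an earlier phase decides. Suppose not.

We first note that in every epoch of the phase,

$$b+1\le6(t+1)a/n. \tag{7}$$

If $|B|\le n/6$, this follows from $a\ge n/3$ and $b\le t$. Otherwise it follows from $t>n/6$ and $a\ge b+1$.

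Combining Propositions 4.4 and 4.5 with (7), and using $t+1\le n$, gives

$$a'\le1560\,a\left(\frac{(t+1)n\Lambda^2}{T}+\frac{(t+1)\Lambda}{\sqrt T}\right)\le1560\,a\,(10^{-8}+10^{-4})\le\frac a2 .$$

The value $a'$ of one epoch is the value $a$ of the next, and $a\le n$ in the first epoch. After $\lfloor\log_2n\rfloor+1$ epochs we would have $a'<1$, which is impossible. This proves the claim.

A phase has at most $n$ epochs. By Lemma 4.1 and the claim, the probability that no head has decided by the end of a given long phase is at most

$$2/(nT^2)\le n^{-3}. \tag{8}$$

The ratio $T/\Lambda^2$ increases with the phase. So all phases after the first long one are long, and the first long one has $T=O((t+1)n\log^2n)$.

A phase has $O(T\log n\,\log(nT))$ rounds. The phases up to the first long one therefore take $O((t+1)n\log^4n)$ rounds in total. With (8) and Proposition 3.3, this gives the high-probability bound.

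Since $T$ doubles in each phase, (8) also gives termination with probability one. The expected number of additional rounds is at most $\sum_\varphi O(T^{-1}\log^2(nT))=O(1)$. Lemma 2.1 converts rounds into latency.

Each round consists of $n$ broadcasts of $O(n+\log r)$ bits, which gives the communication bound. In round $r$, the values $D$ and $\rho$ are rationals of polynomial size whose denominators divide $(n-f)^r$. The audits compare polynomially many sums with thresholds whose squares are integers. Hence the computation is polynomial. ∎

**Remark 1.** For $n>3f+1$, the first $3f+1$ players can run the protocol and announce their outputs. Every other player adopts a bit announced by $f+1$ of them. This gives $\tilde O((t+1)f)$ rounds.

## 5 Discussion

We have reduced the latency of full-information asynchronous agreement at optimal resilience from $\tilde O(n^{12})$ to $\tilde O(n^2)$, while keeping the computation polynomial. Our bound counts rounds of reliable broadcast, so it also controls the total communication, which is $\tilde O(n^6)$ bits with high probability.

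The protocol does not need to identify a corrupted player with certainty, or to reach agreement on a blacklist. It is enough that each dispute is charged equally to both sides and that averaging preserves this balance.

The constants are large, and we have not optimized them or the logarithmic factors. In the worst case, our bound remains a factor $\tilde O(n)$ above the lower bound of [4], and this paper does not close that gap.

---

# Supplementary Material

## S.1 Related literature

The closest work is that of Huang, Pettie and Zhu [15, 16], which builds on King and Saia [19]. These protocols repeat a collective coin toss inside the agreement loop of [6, 7] and exclude players whose tosses look suspicious. Several of our ingredients have counterparts there:

- Their blackboards leave at most one vote per player in doubt, as our line 4 does.
- They use pairwise correlations, and charge a suspicious pair equally through a fractional matching.
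- In [16], they consider correlating votes with the direction favored by the adversary. The scheduler can choose that direction after the votes are cast, which is one of the difficulties they must overcome. Our statistic $L_p$ uses the position $Z(v)$, which is fixed before the toss.

Treating a conflict between two players as evidence that one of them is corrupted is also standard in multi-party computation [5].

For crash faults, Aspnes and Herlihy [3] reach consensus through a shared random walk. Aspnes [1] makes the walk itself decide by adding an outward drift. We carry the drift in an averaged state rather than in the votes. Delayed drift therefore cannot be stored and released later, and this is what gives (4).

The inequality in S.2 is a standard consequence of Ville's inequality [14]. Forming one test supermartingale for each candidate set of indices, and using only that of the true set, is a device also found in online closed testing [13]. Here the adversary picks the true set adaptively, so we pay for a union bound.

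Other models admit faster protocols. See [17] for non-adaptive corruptions and [9, 20] for adversaries without full information. The synchronous version of our model is studied in [11].

## S.2 Proof of Lemma 4.1

A *toss* is a sign drawn for a vote of the given epoch by a player that is uncorrupted at that moment. List the tosses $\xi_1,\xi_2,\dots$ in real-time order. There are at most $nT$ of them, and each is fair given the preceding history. The votes of an honest player are exactly its tosses.

Suppose each coefficient $c_k$ is determined by the history before $\xi_k$. Since $\cosh z\le e^{z^2/2}$, the process

$$\exp\Big(\lambda\sum_{k\le h}c_k\xi_k-\frac{\lambda^2}2\sum_{k\le h}c_k^2\Big)$$

is a nonnegative supermartingale in $h$ that starts at $1$. For $W,y>0$, Ville's inequality with $\lambda=\pm\sqrt{2y/W}$ gives

$$\mathbb P\Big(\Big|\sum_kc_k\xi_k\Big|>\sqrt{2Wy}\ \text{ and }\ \sum_kc_k^2\le W\Big)\le2e^{-y}. \tag{S.1}$$

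We apply (S.1) to four families of coefficients. None of them refers to $H$. When a toss is made, the ancestors of its vote $v$ and the value $Z(v)$ are already fixed, so all these coefficients are admissible.

1. **Blocks.** For each player and each interval of $m$ indices in $\{1,\dots,T\}$, give coefficient $1$ to the player's tosses with these indices. Take $W=m$ and $y=\Lambda$.
2. **Steering.** For each player and each $i\le T$, give coefficient $Z(v)$ to its first $i$ tosses. Take $W=25\nu^2T$ and $y=\Lambda$.
3. **Pairs.** For each pair $\{p,q\}$ and all $i,j\le T$, consider the first $i$ tosses of $p$ and the first $j$ tosses of $q$. The coefficient of one of these is the sum of the other player's considered tosses that were made earlier and are not among its ancestors. Take $W=4T\Lambda$ and $y=\Lambda$.
4. **Sets.** For each set $J$ of players and each $V'\in\{1,\dots,nT\}$, consider the tosses of players outside $J$. The coefficient of a toss $v$ of $p$ is $Z(v)+\sum_{q\notin J\cup\{p\}}A_q(v)$. Here $A_q(v)$ is the sum of the tosses of $q$ that were made earlier and are not ancestors of $v$. Take $W=8n^2\Lambda V'$ and $y=(|J|+1)\Lambda$.

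All other coefficients are zero. We have $e^{-\Lambda}\le(nT)^{-4}$ and $\sum_Je^{-|J|\Lambda}\le2$. So the events in (S.1) have total probability at most

$$\big(2nT^2+2nT+n^2T^2+4nT\big)e^{-\Lambda}\le2(nT)^{-2}.$$

Assume that none of them occurs. We verify the three conditions.

**(G1).** In the first two families the condition $\sum_kc_k^2\le W$ always holds, because every vote has $|Z(v)|<5\nu$. This gives (G1).

**(G2).** Let $p,q\in H$. By Fact 1, an honest vote cannot be an ancestor of a vote that was tossed before it. Hence the sum in the third family equals $C_{pq}(i,j)$, with each concurrent pair assigned to its later toss.

Each coefficient $c_k$ is the sum of a block of honest votes, say of length $m_k$. By (G1), $c_k^2\le2\Lambda m_k$. The total $\sum_km_k$ is the number of concurrent pairs involved.

By Lemma 3.2(a), a vote is concurrent with at most one vote of each other player in the same or an earlier step. Therefore $\sum_km_k\le2T$ and $\sum_kc_k^2\le4T\Lambda$. It follows that

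$$|C_{pq}(i,j)|\le\sqrt{8T\Lambda^2}=\theta .$$

**(G3).** We may assume $V\ge1$, since otherwise $M=0$. Let $J$ consist of the $b$ players in $B$ that were not retired in an earlier epoch of the phase.

A player in $B\setminus J$ makes no toss in this epoch. Indeed, if it creates a head while still uncorrupted, then its retired head from the earlier epoch is an ancestor, so the new head is not a vote. The tosses of players outside $J$ are thus exactly the honest votes, and the sum in the fourth family equals $M$.

Let $m_k$ be the number of earlier honest tosses that are concurrent with the $k$-th toss. Each $A_q(v)$ is the sum of a block. By the Cauchy–Schwarz inequality and (G1),

$$c_k^2\le2Z(v)^2+2n\sum_qA_q(v)^2\le50\nu^2+4n\Lambda m_k .$$

By Lemma 3.2(a), the epoch has at most $nV$ concurrent pairs. Together with (1), this gives

$$\sum_kc_k^2\le(50\nu^2+4n^2\Lambda)V\le8n^2\Lambda V .$$

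The member of the fourth family with this $J$ and with $V'=V$ now yields $M^2\le16(b+1)n^2\Lambda^2V$. ∎
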